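# Mixed dynamics on convex surfaces and Percival's conjecture

Claude

*Autonomous unpublished manuscript*

## Abstract

We investigate classical and quantum dynamics on positively curved surfaces whose phase space is neither ergodic nor completely integrable.

Percival conjectured that the eigenfunctions of such a mixed system divide into a regular family and a chaotic family. Our first result shows that this is false for smooth Schrödinger operators in two dimensions. We construct a metric on the hemisphere, arbitrarily close to the round one, whose billiard flow is ergodic on about half of phase space and completely integrable on the rest. For a suitable smooth potential, no subsequence of eigenfunctions of positive lower density equidistributes in the ergodic region.

The metric comes from our second result, a realisation theorem. Every small reversible perturbation of the geodesic flow of a positively curved two-sphere is smoothly conjugate to a Riemannian geodesic flow. This also yields convex surfaces with positive Liouville entropy, and a $C^\infty$ closing lemma for geodesics on convex surfaces.

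## 1. Introduction

Quantum chaos asks how the dynamics of a Hamiltonian flow are reflected in the eigenfunctions of its quantisation. For ergodic flows, the quantum ergodicity theorem answers this for almost all eigenfunctions. For flows that are partly ergodic and partly integrable, the expected answer is a conjecture of Percival. Smooth examples on which to test it are scarce, because it is hard to build a Riemannian metric with prescribed dynamics.

In Section 1.1 we recall the conjecture and state our counterexample. In Section 1.2 we state the realisation theorem on which it rests. Section 1.3 outlines the proofs.

### 1.1. Mixed systems

Let $(M,g)$ be a compact Riemannian manifold, possibly with boundary, and let $\mu_L$ be the Liouville probability measure on $S^*M$. Let $\Delta_g$ be the positive Laplacian and $V$ a smooth real potential. We write $(u_j)$ for an orthonormal basis of Dirichlet eigenfunctions of $\Delta_g+V$, ordered by increasing eigenvalue.

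For $a\in C^\infty(S^*M)$ supported away from $\partial M$, let $\operatorname{Op}(a)$ be a pseudodifferential operator of order zero with principal symbol $a$. A subsequence of $(u_j)$ *equidistributes in $U$* if along it
$$\langle \operatorname{Op}(a)u_j,u_j\rangle\to\frac1{\mu_L(U)}\int_U a\,d\mu_L$$
for every such $a$.

**Conjecture 1.1 (Percival's conjecture).** *Suppose that the billiard flow is ergodic on an invariant set $U\subset S^*M$ and completely integrable on its complement. Then there are $A,B\subset\mathbb N$ such that*

1. *$A\cup B$ has density $1$, and $A$ has density $\mu_L(U)$;*
2. *$(u_j)_{j\in A}$ equidistributes in $U$;*
3. *the semiclassical measures of $(u_j)_{j\in B}$ are supported in the complement of $U$.*

The conjecture goes back to [Pe]. This formulation is that of Gomes [Go1, §1.5], who states it for $V=0$.

Galkowski [Ga] proved that, along a subsequence of full density, semiclassical measures restrict to multiples of $\mu_L$ on $U$. The conjecture asserts that each eigenfunction puts essentially all of its mass in $U$, or none of it. Barnett and Betcke [BB] found numerical support for this in the mushroom billiard. Gomes [Go1] proved a weak form, with upper densities in place of densities, for almost every mushroom. His argument varies a parameter, following Hassell [Has]. Parameter variation also gives non-equidistribution in KAM systems [Go2, GH] and bouncing ball modes in elliptical stadia [LZ].

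Our first theorem goes in the opposite direction.

**Theorem 1.2.** *Let $M$ be the closed upper hemisphere, let $m\in\mathbb N$ and let $0<\varepsilon<1/4$. There exist a smooth metric $g$ on $M$ that is $\varepsilon$-close in $C^m$ to the round metric, a smooth real potential $V$, open invariant sets $U\subset D\subset S^*M$, and integers $N_k\to\infty$ with the following properties.*

1. *The billiard flow is ergodic on $U$ and completely integrable on $S^*M\setminus U$.*
2. *We have $|\mu_L(U)-\frac12|<\varepsilon$ and $\mu_L(D)>1-\varepsilon$.*
3. *For every orthonormal basis of Dirichlet eigenfunctions of $\Delta_g+V$, and every $a\in C_c^\infty(D)$ supported away from $\partial M$ with $\int a\,d\mu_L=0$,*
$$\lim_{k\to\infty}\frac1{N_k}\sum_{j\le N_k}\big|\langle \operatorname{Op}(a)u_j,u_j\rangle\big|=0. \tag{1.1}$$

*Consequently, every subsequence of $(u_j)$ that equidistributes in $U$ has lower density zero, and Conjecture 1.1 fails for $\Delta_g+V$.*

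Thus, along the scales $N_k$, the eigenfunctions behave as if the flow were ergodic on all of $D$. They do not distinguish $U$ from the invariant tori that fill $D\setminus U$.

**Remark 1.3.** The potential is produced by the construction. By conjugating with a ground state, one may regard the operator as the Laplacian of $g$ with respect to a smooth density, up to an additive constant. We do not know how to arrange $V=0$, so the conjecture for the pure Laplace–Beltrami operator is not decided here. The scales $N_k$ are very sparse, and we make no claim about the weak form of the conjecture. Finally, the example is not generic: the tori in $D\setminus U$ all have the same frequency vector.

### 1.2. Geodesic flows on convex surfaces

By a *convex surface* we mean $S^2$ with a smooth metric of positive curvature. A *reversible Hamiltonian* is a smooth positive function $H$ on $T^*S^2\setminus0$, homogeneous of degree one, with $H(x,-\xi)=H(x,\xi)$. Dual norms of reversible Finsler metrics are examples.

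Reversible Hamiltonians can be perturbed locally in phase space. Riemannian metrics cannot, since a change of metric near a point affects every direction through that point. Our second theorem shows that, up to conjugacy, this is no restriction on a convex surface.

**Theorem 1.4.** *Let $(S^2,g_*)$ be a convex surface, let $m\in\mathbb N$ and let $\varepsilon>0$. Every reversible Hamiltonian $H$ in a sufficiently small $C^\infty$ neighbourhood of $\|\xi\|_{g_*}$ can be written as*
$$H=\|\xi\|_g\circ\Psi .$$
*Here $g$ is a smooth metric, conformal to $g_*$ and $\varepsilon$-close to it in $C^m$, and $\Psi$ is a homogeneous symplectomorphism of $T^*S^2\setminus 0$. In particular, the flow of $H$ is smoothly conjugate to the geodesic flow of $g$.*

**Corollary 1.5.**

1. *There are metrics on $S^2$, arbitrarily $C^\infty$-close to the round metric, whose geodesic flow has positive entropy with respect to Liouville measure.*
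2. *Given a convex surface $(S^2,g_*)$ and a nonempty open set $O$ of cotangent directions, there are metrics arbitrarily $C^\infty$-close to $g_*$ with a closed geodesic whose lift meets $O$.*

Donnay [Do] constructed metrics on $S^2$ with positive Liouville entropy, but these have regions of negative curvature. Knieper and Weiss [KW] obtained positive *topological* entropy on convex surfaces. Burago and Ivanov [BI] obtained positive Liouville entropy for Finsler perturbations of the round four-sphere. To our knowledge, no Riemannian convex surface with positive Liouville entropy was known. For the second statement, Rifford [Ri] proved a closing lemma for geodesic flows in the $C^1$ topology, and Irie [Ir] proved one for three-dimensional Reeb flows in the $C^\infty$ topology. We deduce the corollary from Theorem 1.4 and the theorems of Berger–Turaev [BT] and Irie.

The closest precursor of Theorem 1.4 is Guillemin's construction of Zoll metrics [Gu], in which the flow to be realised is periodic. The linear fact behind our theorem is a quantitative dual form of a result of Flaminio [Fl], recalled in [Han]: on a convex surface, even invariant distributions are determined by their projections to the base.

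### 1.3. Outline

Section 2 fixes notation. In Section 3 we show that, on a convex surface, every even function on the cosphere bundle is cohomologous to a function on the base, with tame estimates. In Section 4 a KAM iteration deduces Theorem 1.4.

In Section 5 we build a mixed Hamiltonian and its quantisation by the conjugation method of Anosov and Katok [AK, Ka]. At each stage the flow is periodic on $D$. On a periodic region, eigenfunctions also follow the much slower flow generated by the averaged zeroth-order term, as in the work of Weinstein [We] and Macià–Rivière [MR]. We arrange that this slower flow crosses the boundary of $U$. In Section 6 we transfer the resulting operator to a Schrödinger operator and prove Theorem 1.2.

## 2. Notations

Let $g_0$ be the round metric on $S^2\subset\mathbb R^3$, and let $Y=(T^*S^2\setminus0)/\mathbb R_+$. We identify $Y$ with the unit level set of any positive Hamiltonian $H$ of degree one, and write $\mu_H$ for the resulting Liouville probability measure. Functions on $Y$ are identified with homogeneous functions of degree zero.

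The Hamiltonian vector field of $F$ is $X_F$, so that $X_FG=-X_GF$. If $F$ has degree one, then $X_F$ descends to $Y$.

Let $\iota(x,\xi)=(x,-\xi)$. A function $F$ is *even* or *odd* if $F\circ\iota=F$ or $F\circ\iota=-F$. The flow of an odd Hamiltonian commutes with $\iota$. Let $r$ denote the reflection $x_3\mapsto-x_3$ and its lift to $T^*S^2$. We call $r$-invariant objects *symmetric*.

For $\rho\in C^\infty(S^2)$ we put
$$g_\rho=e^{2\rho}g_0,\qquad H_\rho=\|\xi\|_{g_\rho}=e^{-\rho}H_0 .$$
By uniformisation, every metric on $S^2$ is isometric to some $g_\rho$.

We write $|\cdot|_s$ for the $C^s$ norm and $\|\cdot\|$ for the $L^2$ norm. We use the standard interpolation, product and composition estimates [Ham]. In particular, if $\Phi^t$ is the flow of a vector field $Z$ with $|Z|_1$ bounded, then for $|t|\le 1$ and $s\ge1$,
$$|v\circ\Phi^t-v|_0\le C|Z|_0|v|_1,\qquad |v\circ\Phi^t|_s\le C_s\big(|v|_s+|Z|_s|v|_1\big). \tag{2.1}$$

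We also fix smoothing operators $\Pi_N$, on $Y$ and on $S^2$, which preserve parity and symmetry and satisfy
$$|\Pi_Nv|_{s+j}\le C_{s,j}N^j|v|_s,\qquad |v-\Pi_Nv|_s\le C_{s,j}N^{-j}|v|_{s+j}. \tag{2.2}$$

## 3. The homological equation

In this section $X=X_{H_\rho}$ is the geodesic vector field of $g_\rho$, and $K$ is its curvature. We assume that
$$K\ge\kappa>0,\qquad |\rho|_5\le b . \tag{3.1}$$
Constants may depend on $\kappa$ and $b$.

**Proposition 3.1.** *For every real even $f\in C^\infty(Y)$ there are a real odd $\chi\in C^\infty(Y)$ and a real $\nu\in C^\infty(S^2)$ such that*
$$X\chi+\nu=f, \tag{3.2}$$
*and for every $s\ge0$,*
$$|\chi|_{s+1}+|\nu|_s\le C_s\big(|f|_{s+5}+|\rho|_{s+5}|f|_5\big). \tag{3.3}$$
*If $\rho$ and $f$ are symmetric, then $\chi$ and $\nu$ can be taken symmetric.*

We use the fibrewise Fourier analysis of Guillemin and Kazhdan [GK]; see also [PSU2]. Let $\partial_\theta$ generate the rotation of the fibres of $Y$, which does not depend on $\rho$. Let $X_\perp=[X,\partial_\theta]$, and let $\Omega_k$ be the space of smooth functions with $\partial_\theta u=iku$. We write $u_k$ for the component of $u$ in $\Omega_k$. Even functions are those with only even components, and $\Omega_0$ consists of the functions on $S^2$.

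We have $X=\eta_++\eta_-$, where
$$\eta_\pm=\tfrac12(X\pm iX_\perp):\Omega_k\to\Omega_{k\pm1}$$
are elliptic, and $\eta_+^*=-\eta_-$ in $L^2(\mu_{H_\rho})$. The structure equations give
$$\|\eta_-u\|^2=\|\eta_+u\|^2+\frac k2\int K|u|^2,\qquad u\in\Omega_k, \tag{3.4}$$
and the Pestov identity
$$\|X\partial_\theta u\|^2+\|Xu\|^2=\|\partial_\theta Xu\|^2+\int K|\partial_\theta u|^2,\qquad u\in C^\infty(Y). \tag{3.5}$$

The next lemma is a positive curvature counterpart of the contraction property of the Beurling transform in [PSU1].

**Lemma 3.2.** *For $k\ge1$, the operator $\eta_+:\Omega_{k-1}\to\Omega_k$ has a right inverse $T_k$ such that*
$$\|T_kf\|\le(2/\kappa)^{1/2}\|f\|\quad(f\in\Omega_k),\qquad \|T_k\eta_-v\|\le\|v\|\quad(v\in\Omega_{k+1}).$$

*Proof.* The operator $\Box=-\eta_+\eta_-$ on $\Omega_k$ is elliptic and self-adjoint, and $\Box\ge\kappa/2$ by (3.4). It is therefore invertible on smooth functions. Put $T_k=-\eta_-\Box^{-1}$. This is a right inverse of $\eta_+$, and $\|T_kf\|^2=\langle\Box^{-1}f,f\rangle$ gives the first bound.

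For the second bound, let $w=\Box^{-1}\eta_-v$, so that $T_k\eta_-v=-\eta_-w$. By (3.4),
$$\|\eta_-w\|^2=\langle\eta_-v,w\rangle=-\langle v,\eta_+w\rangle\le\|v\|\,\|\eta_-w\|. \qquad\square$$

Lemma 3.2 will give control of vertical derivatives only. The equation itself supplies the remaining derivatives.

**Lemma 3.3.** *If $\chi,f\in C^\infty(Y)$ satisfy $\partial_\theta X\chi=\partial_\theta f$, then for $s\ge1$,*
$$\|\chi\|_{H^s}\le C_s\Big(\|f\|_{H^s}+\|\partial_\theta^s\chi\|+(1+|\rho|_{s+2})\|\chi\|\Big). \tag{3.6}$$

*Proof.* The fields $X,X_\perp,\partial_\theta$ form a frame, and $X_\perp u=X\partial_\theta u-\partial_\theta Xu$. Hence (3.5) gives
$$\|u\|_{H^1}\le C\big(\|\partial_\theta Xu\|+\|\partial_\theta u\|+\|u\|\big). \tag{3.7}$$
This proves the case $s=1$, so assume $s\geq2$.

Let $Z_1,Z_2,Z_3$ be the lifts to $Y\cong SO(3)$ of the rotation fields of $S^2$. They form a frame and commute with $\partial_\theta$. Write $X=\sum a_iZ_i$, and put $A_j=1+\max_i|a_i|_j$. The coefficients are smooth functions of $\rho$ and $d\rho$, so $A_j\le C_j(1+|\rho|_{j+1})$. In particular $A_2$ is bounded.

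We apply (3.7) to $u=Z^\beta\chi$ with $|\beta|\le s-1$. We have
$$\partial_\theta XZ^\beta\chi=Z^\beta\partial_\theta f+\partial_\theta[X,Z^\beta]\chi .$$
In the last term, every derivative of $\chi$ of order $s$ contains $\partial_\theta$, and its coefficient involves at most one derivative of the $a_i$. Thus
$$\|\chi\|_{H^s}\le C_s\Big(\|f\|_{H^s}+\|\partial_\theta\chi\|_{H^{s-1}}+\sum_{i=0}^{s-1}A_{s+1-i}\|\chi\|_{H^i}\Big).$$
By interpolation, the sum is at most $C_s(\|\chi\|_{H^{s-1}}+A_{s+1}\|\chi\|)$.

Since $\partial_\theta$ commutes with the elliptic operator $\sum Z_i^2$, the spectral theorem and Young's inequality give, for every $\delta>0$,
$$\|\partial_\theta\chi\|_{H^{s-1}}+\|\chi\|_{H^{s-1}}\le\delta\|\chi\|_{H^s}+C_{s,\delta}\big(\|\partial_\theta^s\chi\|+\|\chi\|\big).$$
Taking $\delta$ small proves (3.6). $\square$

*Proof of Proposition 3.1.* Suppose first that $f$ has finitely many Fourier components. We solve downwards from infinity. Set $\chi_j=0$ for large $j$, and define
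$$\chi_{k-1}=T_k\big(f_k-\eta_-\chi_{k+1}\big),\qquad k=2,4,6,\dots$$
Put $\chi_{-j}=\overline{\chi_j}$. Then $\chi=\sum\chi_j$ is smooth, real and odd, and $(X\chi)_k=f_k$ for all $k\ne0$. Thus $\nu=f-X\chi$ is a function on $S^2$.

By Lemma 3.2 and the Cauchy–Schwarz inequality, for $j\ge1$,
$$\|\chi_j\|\le C\sum_{k>j}\|f_k\|\le C_sj^{-s-3/2}\|\partial_\theta^{s+2}f\| .$$
Hence $\|\partial_\theta^s\chi\|\le C_s\|f\|_{H^{s+2}}$ for all $s\ge0$. Lemma 3.3 now gives
$$\|\chi\|_{H^s}\le C_s\big(\|f\|_{H^{s+2}}+|\rho|_{s+2}\|f\|_{H^2}\big).$$

The map $f\mapsto\chi$ is linear, and Fourier truncations converge in every $H^s$. So this map extends to all smooth even $f$, with the same bounds. The embedding $H^{s+3}\subset C^{s+1}$ gives (3.3) for $\chi$, and the product estimate gives it for $\nu=f-X\chi$. In the symmetric case, we average the solution over $r$. $\square$

## 4. The iterative scheme

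### 4.1. The KAM step

We write a reversible Hamiltonian as $H=e^fH_\rho$, with $f$ even. The step below trades most of $f$ for a change of $\rho$ and a change of coordinates. High norms are measured by
$$B_s=1+|\rho|_{s+1}+|f|_s .$$

**Proposition 4.1.** *Suppose that $\rho$ satisfies (3.1), that $N\ge1$, and that $N|f|_5\le1$. Let $\chi,\nu$ be given by Proposition 3.1, and put $\tilde\chi=\Pi_N\chi$ and $\tilde\nu=\Pi_N\nu$. Let $\Phi^t$ be the flow of $F=\tilde\chi H_\rho$. Then*
$$H\circ\Phi^1=e^{f_+}H_{\rho_+},\qquad\rho_+=\rho-\tilde\nu,$$
*where $f_+$ is even, and for all $s\ge5$,*
$$|f_+|_0\le CN|f|_5^2+C_sN^{5-s}B_s, \tag{4.1}$$
$$B_s^++|\tilde\chi|_{s+1}+|\tilde\nu|_{s+1}\le C_sN^6B_s . \tag{4.2}$$
*Here $B_s^+$ is formed from $\rho_+$ and $f_+$. Symmetry is preserved.*

*Proof.* Since $F$ is odd, $H\circ\Phi^1$ is reversible. We have $X_F\log H_\rho=-X\tilde\chi$, and therefore
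$$f_+=f\circ\Phi^1-\int_0^1(X\tilde\chi)\circ\Phi^t\,dt-\tilde\nu . \tag{4.3}$$

Let $Z$ be the vector field induced by $X_F$ on $Y$. From (3.3) and (2.2),
$$|Z|_0+|\tilde\chi|_1\le C|f|_5,\qquad |Z|_1+|X\tilde\chi|_1\le CN|f|_5\le C .$$
Moreover, (3.3) gives $|\chi|_{s-4}+|\nu|_{s-5}\le C_sB_s$. Consequently
$$|\tilde\chi|_{s+1}+|Z|_s+|X\tilde\chi|_s\le C_sN^5B_s,\qquad|\tilde\nu|_{s+1}\le C_sN^6B_s .$$
Applying (2.1) to (4.3) proves (4.2).

Next we use (3.2) to rewrite (4.3) as
$$f_+=(f\circ\Phi^1-f)-\int_0^1\big((X\tilde\chi)\circ\Phi^t-X\tilde\chi\big)\,dt+X(\chi-\tilde\chi)+(\nu-\tilde\nu).$$
By (2.1), the first two terms are at most $CN|f|_5^2$. By (2.2), the last two are at most $C_sN^{5-s}B_s$. This proves (4.1). $\square$

### 4.2. Convergence

We prove Theorem 1.4 in a slightly more precise form.

**Proposition 4.2.** *Theorem 1.4 holds with $\Psi$ the time-one map of a smooth family $(F_t)_{0\le t\le1}$ of odd Hamiltonians of degree one. The map induced by $\Psi$ on $Y$ is $\varepsilon$-close to the identity in $C^0$. If $g_*=g_{\rho_*}$, with $\rho_*$ and $H$ symmetric, then $g$ and $F_t$ are symmetric.*

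*Proof.* We may assume that $g_*=g_{\rho_*}$ and $m\ge5$. Fix $\kappa$ and $b$ so that (3.1) holds in a $C^5$ neighbourhood of $\rho_*$. Put $s=\max(100,3m)$ and $N_n=N_0^{(3/2)^n}$, where $N_0$ is large.

Write $H=e^{f_0}H_{\rho_*}$ and assume that $|f_0|_s\le N_0^{-20}$. We apply Proposition 4.1 repeatedly, with $N=N_n$ at the $n$th step, and index all the resulting objects by $n$. We claim that (3.1) holds at every step, and that
$$|f_n|_0\le N_n^{-20},\qquad B_{s,n}\le N_n^{13}. \tag{4.4}$$

This is true for $n=0$. Suppose that it is true up to $n$. Interpolation gives
$$|f_n|_5\le CN_n^{-20+165/s}\le N_n^{-18},$$
so the step applies. By (4.1) and (4.2),
$$|f_{n+1}|_0\le C\big(N_n^{-35}+N_n^{18-s}\big)\le N_{n+1}^{-20},\qquad B_{s,n+1}\le CN_n^{19}\le N_{n+1}^{13}.$$
Interpolating between $|\tilde\nu_n|_0\le CN_n^{-18}$ and $|\tilde\nu_n|_s\le CN_n^{19}$ gives $|\tilde\nu_n|_m\le N_n^{-5}$. Thus $|\rho_{n+1}-\rho_*|_m\le\sum_jN_j^{-5}$, which is as small as we please. This proves the claim.

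We next show convergence in every norm. For any $s'\ge5$, (4.2) gives $B_{s',n+1}\le N_n^{13/2}B_{s',n}$ for all large $n$. Hence
$$B_{s',n}=O(N_n^{13})\quad\text{for every } s'. \tag{4.5}$$

Suppose that $|f_n|_0=O(N_n^{-d})$ for some $d\ge20$. Interpolating with (4.5), for large $s'$, gives $|f_n|_5=O(N_n^{1-d})$. Then (4.1), again with large $s'$, gives
$$|f_{n+1}|_0=O(N_n^{3-2d})=O(N_{n+1}^{-d-4}).$$
So $|f_n|_0$ decays faster than every power of $N_n$. By (4.5) and interpolation, so does every $C^{s'}$ norm of $f_n$. By (3.3) and (2.2), the same is true of $\tilde\chi_n$ and $\tilde\nu_n$. In particular, $\rho_n$ converges in $C^\infty$ to some $\rho$.

Let $F^{(n)}=\tilde\chi_nH_{\rho_n}$, with time-one map $\Phi_n$. Choose bump functions $\beta_n$ of integral one, supported in $(1-2^{-n},1-2^{-n-1})$, by rescaling a fixed one. Then
$$F_t=-\sum_n\beta_n(t)F^{(n)}$$
is smooth up to $t=1$. Its flow at time $1-2^{-n}$ is $\Phi_{n-1}^{-1}\circ\dots\circ\Phi_0^{-1}$. Since
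$$H\circ\Phi_0\circ\dots\circ\Phi_{n-1}=e^{f_n}H_{\rho_n},$$
letting $n\to\infty$ gives $H=H_\rho\circ\Psi$. Finally, $\Psi$ moves points of $Y$ by at most $C\sum_nN_n^{-18}$. $\square$

*Proof of Corollary 1.5.* (1) Berger and Turaev [BT] proved that there are smooth area-preserving diffeomorphisms of the closed disc, arbitrarily $C^\infty$-close to the identity, with positive metric entropy. Such a map has a small generating function. We extend this function with compact support to a larger disc, and multiply it by $t\in[0,1]$. This shows that the map is a restriction of the time-one map of a small, compactly supported, time-dependent Hamiltonian $h$.

Choose a small disc $\Sigma$ transverse to the round geodesic flow, whose saturation by the flow is disjoint from its image under $\iota$. Near $\Sigma$ there are symplectic coordinates $(t,E,\zeta)$, with $\zeta\in\Sigma$, in which $H_0=E$. Rescale $h$ in time and space so that it is supported in this box. Replace the hypersurface $\{E=1\}$ by $\{E+h(t,\zeta)=1\}$, and make the corresponding change in the image of the box under $\iota$.

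The new hypersurface is the unit level set of a reversible Hamiltonian $H$ close to $H_0$. The return map of the round flow to $\Sigma$ is the identity, so the return map of $H$ is the map generated by $h$. By Abramov's formula, the flow of $H$ has positive Liouville entropy. Now apply Theorem 1.4.

(2) We use the following result of Irie [Ir, proof of Lemma 3.1]. If $\lambda$ is a contact form on a closed three-manifold, and $h\ge0$ is smooth and not identically zero, then for some $t\in[0,1]$ the form $(1+th)\lambda$ has a closed Reeb orbit meeting $\operatorname{supp}h$.

Take $h$ small, even and supported in $O'\cup\iota O'$, where $O'\Subset O$ is open. Then some reversible Hamiltonian $\|\xi\|_{g_*}/(1+th)$ has a closed orbit meeting $O'\cup\iota O'$. Reversing the orbit if necessary, it meets $O'$. Proposition 4.2 carries it to a closed geodesic meeting $O$. $\square$

## 5. A mixed system and its quantisation

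### 5.1. The integrable model

Let $I_1=H_0$, let $I_2$ be the angular momentum about the $x_1$-axis, and put $z=I_2/I_1\in[-1,1]$. Both $\iota$ and $r$ change the sign of $z$.

On $\{0<z<1\}$, the flows of $I_1$ and $I_2$ generate a free action of $\mathbb T^2$. We measure angles $\varphi=(\varphi_1,\varphi_2)$ from the Lagrangian section
$$x=(\cos\vartheta,\sin\vartheta,0),\qquad\xi=I_1e_3,\qquad0<\vartheta<\pi/2 .$$
This gives action-angle coordinates, with $X_{I_i}=\partial_{\varphi_i}$. The section is fixed by $r\iota$, so $r\iota$ acts by $\varphi\mapsto-\varphi$.

We shall define functions on $\{z>0\}$ and extend them symmetrically. The extension is even, or odd, exactly when the function is even, or odd, in $\varphi$.

Fix a small $\varepsilon_0>0$, and put
$$U_0=\{\tfrac14<|z|<\tfrac34\},\qquad D_0=\{\varepsilon_0<|z|<1-\varepsilon_0\},\qquad\mathcal R=\{\tfrac12\varepsilon_0<|z|<1\}.$$
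Write $U_0^+=U_0\cap\{z>0\}$. Let $\ell$ be a smooth even function with $\ell(z)=|z|$ for $|z|\ge\varepsilon_0/2$. For small $\alpha$, define the symmetric reversible Hamiltonian
$$p_\alpha=I_1\big(1+\alpha\ell(z)\big).$$
On $\mathcal R\cap\{z>0\}$ it equals $I_1+\alpha I_2$.

Suppose that $\alpha$ is rational with denominator $q$. Then the flow of $p_\alpha$ has period $2\pi q$ on $\mathcal R$. Its orbits in $Y\cap\mathcal R\cap\{z>0\}$ are the level sets of
$$y=I_2/p_\alpha,\qquad\psi=q(\varphi_2-\alpha\varphi_1)\in\mathbb R/2\pi\mathbb Z .$$
The variable $y$ is an increasing function of $z$. The measure $\mu_{p_\alpha}$ is a constant multiple of $dy\,d\varphi$ on this region, and
$$X_y\psi=q/p_\alpha . \tag{5.1}$$
Thus the Hamiltonian $p_\alpha s(y,\psi)$ commutes with $p_\alpha$, and it induces the Hamiltonian flow of $qs$ on the $(y,\psi)$-annulus.

**Lemma 5.1.** *Let $\alpha$ be rational, let $f_1,\dots,f_k\in C(Y)$ and let $\delta>0$. There is a smooth Hamiltonian $S=p_\alpha s(y,\psi)$, supported in $U_0$, with $s$ odd and $\pi$-periodic in $\psi$, whose time-one map $G$ has the following property. For each $i$, the average of $f_i\circ G$ over the angles $\varphi$ is within $\delta$ of a constant in $L^1(U_0^+,\mu_{p_\alpha})$.*

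*Proof.* We first build an approximate quarter turn of the open unit square centred at the origin. For an even integer $d$, let $\mathcal S(u,v)$ be the area enclosed by the level curve of $u^d+v^d$ through $(u,v)$. The Hamiltonian flow of $\mathcal S$ has period one and commutes with the quarter turn. Its time-$\frac14$ map is therefore a quarter turn.

Given $\eta>0$, take $d$ so large that $\{\mathcal S\le1-\eta/2\}$ lies in the square. Let $\phi$ be smooth, constant near $0$ and zero on $[1-\eta/2,\infty)$, with $\phi'=\frac14$ on $[\eta,1-\eta]$. Then $\phi(\mathcal S)$ is smooth and compactly supported. Its time-one map is a quarter turn outside a set of area $2\eta$.

Let $(y_-,y_+)$ be the range of $y$ on $U_0^+$, and let $n$ be a large even integer. We transplant this map affinely to the rectangle $(y_-,y_+)\times(0,\pi/n)$. We extend its Hamiltonian to be odd and $2\pi/n$-periodic in $\psi$, and divide by $q$. This defines $s$. Let $h$ be the resulting map of the annulus.

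Let $\bar f_i(y,\psi)$ be the average of $f_i$ over the closed orbits of $p_\alpha$. Since $G$ commutes with this flow, the average of $f_i\circ G$ over $\varphi$ equals
$$\frac1{2\pi}\int_0^{2\pi}\bar f_i\big(h(y,\psi)\big)\,d\psi .$$
Replacing $h$ by the exact quarter turn of each of the $2n$ rectangles changes this function by $O(\eta)$ in $L^1$. The exact quarter turn sends each segment $y=\text{const}$ onto a segment $\psi=\text{const}$ crossing the whole rectangle. After the replacement, the integral is thus a Riemann sum in $\psi$ for the mean of $\bar f_i$ over the annulus. It converges to that mean as $n\to\infty$, uniformly in $y$. $\square$

### 5.2. Quantisation

Let $\Psi^d$ be the Fréchet space of classical pseudodifferential operators of order $d$, acting on half-densities on $S^2$. We write $\sigma$ for the principal symbol, so that $\sigma(i[A,B])=X_{\sigma(A)}\sigma(B)$. An operator is *symmetric* if it commutes with $r^*$. It is *real* or *imaginary* if it commutes or anticommutes with complex conjugation.

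Let $\mathcal P^d\subset\Psi^d$ be the closed subspace of self-adjoint operators with vanishing subprincipal symbol. It contains every $\Delta_g$ when $d=2$, and the square of an element of $\mathcal P^1$ lies in $\mathcal P^2$.

Using the Weyl calculus in charts and averaging over $r$, we fix a linear quantisation $\operatorname{Op}$ sending real homogeneous symbols of degree $d$ into $\mathcal P^d$. We choose it to send symmetric, even and odd symbols to symmetric, real and imaginary operators respectively.

We use two standard facts.

* **Egorov's theorem** (see [DG] for the subprincipal calculus). Let $F_t\in\mathcal P^1$ be a smooth family, and let $W_t$ solve $\partial_tW_t=-iF_tW_t$ with $W_0=1$. Then $A\mapsto W_t^*AW_t$ is a continuous automorphism of $\Psi^d$ and of $\mathcal P^d$. It composes the principal symbol with the flow of $\sigma(F_t)$.
* **Joint functional calculus** [CdV]. Let $\Lambda=(\Delta_{g_0}+\frac14)^{1/2}$, and let $J$ be the self-adjoint generator of rotations about the $x_1$-axis. If $\phi$ is smooth and real, then $\Lambda^d\phi(J/\Lambda)$ lies in $\mathcal P^d$ and has principal symbol $I_1^d\phi(z)$.

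We quantise $p_\alpha$ by the real symmetric operator
$$\hat p_\alpha=\Lambda+\alpha L,\qquad L=\Lambda\,\ell(J/\Lambda).$$

**Lemma 5.2.** *Let $\alpha$ be rational. Let $S$ be a real, symmetric, odd symbol of degree one, with support a compact subset of $\mathcal R$ in $Y$, such that $X_{p_\alpha}S=0$. Then $S$ is the principal symbol of a symmetric imaginary operator $\hat S\in\mathcal P^1$ that commutes with $\hat p_\alpha$.*

*Proof.* Choose a real $\zeta\in C_c^\infty((\varepsilon_0/2,1))$ with $\zeta(z)=1$ on $\operatorname{supp}S\cap\{z>0\}$. Put $E=\zeta(J/\Lambda)$ and $T=\Lambda+\alpha J$, so that $TE=\hat p_\alpha E$.

The spectrum of $T$ lies in $\frac12+q^{-1}\mathbb Z$, so $e^{2\pi iqT}$ is a scalar. Hence
$$A=\frac1{2\pi q}\int_0^{2\pi q}e^{itT}E\operatorname{Op}(S\mathbf 1_{z>0})Ee^{-itT}\,dt$$
commutes with $T$. It has a factor $E$ on each side, so it also commutes with $\hat p_\alpha$. By Egorov's theorem, $A\in\mathcal P^1$ and $\sigma(A)=S\mathbf 1_{z>0}$.

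We take for $\hat S$ the part of $A+r^*Ar^*$ that anticommutes with complex conjugation. It commutes with $\hat p_\alpha$ because $\hat p_\alpha$ is real and symmetric. $\square$

### 5.3. The inductive construction

We fix three pieces of data.

* A dense sequence $(f_i)_{i\ge1}$ in $C(Y)$.
* A function $\beta\in C_c^\infty((\varepsilon_0/2,1))$ equal to $1$ on $[\varepsilon_0,1-\varepsilon_0]$.
* A sequence $(w_i)_{i\ge0}$ of real smooth functions of $|z|$, compactly supported in $D_0$ and constant on $U_0$. We take it to be $L^2$-dense among all real functions of $|z|$ that vanish outside $D_0$ and are constant on $U_0$, and we take $w_0\ge0$ nonzero.

Let $q_0$ be a large power of $2$. We start with
$$\alpha_0=1/q_0,\qquad\Theta_0=\mathrm{id},\qquad W_0=1,\qquad P_0=\hat p_{\alpha_0},\qquad B_0=0 .$$

Along the way we choose nested closed balls $\mathcal N_k\subset\Psi^1\times\Psi^0$, centred at $(P_k,B_k)$, with radii tending to zero. We take $q_0$ so large, and $\mathcal N_0$ so small, that $\sigma(P)$ is as close to $H_0$ as we wish for $(P,B)\in\mathcal N_0$. In particular, all the Liouville measures below are uniformly comparable.

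We write $y_k,\psi_k$ for the variables of Section 5.1 associated with $\alpha_k$. Stage $k\ge1$ has four steps.

**Step 1: the conjugation.** Apply Lemma 5.1 with $\alpha=\alpha_{k-1}$ and $\delta=1/k$ to the functions $f_i\circ\Theta_{k-1}$, $i\le k$. This gives $S_k$ and $G_k$, and Lemma 5.2 gives $\hat S_k$. Put
$$\Theta_k=\Theta_{k-1}\circ G_k,\qquad W_k=W_{k-1}e^{-i\hat S_k}.$$
The map $\Theta_k$ commutes with $r$ and $\iota$, preserves $U_0^+$, and is the identity outside $U_0$. The unitary $W_k$ is real and symmetric, and $\sigma(W_kAW_k^*)=\sigma(A)\circ\Theta_k^{-1}$.

**Step 2: the frequency.** Let $q_k\ge q_{k-1}^2$ be a large power of $2$, and put
$$\alpha_k=\alpha_{k-1}+1/q_k,\qquad P_k=W_k\hat p_{\alpha_k}W_k^* .$$
The denominator of $\alpha_k$ is $q_k$. Since $\hat S_k$ commutes with $\hat p_{\alpha_{k-1}}$,
$$P_k-P_{k-1}=q_k^{-1}W_kLW_k^* .$$
So for large $q_k$, the pair $(P_k,B_{k-1})$ lies in the interior of $\mathcal N_{k-1}$.

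As $q_k\to\infty$, the closed orbits of $p_{\alpha_k}$ equidistribute in the tori $z=\text{const}$. By Step 1, we can therefore also arrange that, for $p=\sigma(P_k)$ and suitable constants $c_{ik}$,
$$\Big\|\frac1{2\pi q_k}\int_0^{2\pi q_k}f_i\circ\exp(tX_p)\,dt-c_{ik}\Big\|_{L^1(U_0^+,\mu_p)}<\frac2k,\qquad i\le k. \tag{5.2}$$

**Step 3: the zeroth-order term.** Let $b_k=\beta(z)\cos\psi_k$, extended symmetrically. Put
$$B_k=B_{k-1}+\delta_k\operatorname{Op}(b_k\circ\Theta_k^{-1}),\qquad Q_k=P_k^2+B_k ,$$
with $\delta_k>0$ so small that $(P_k,B_k)$ lies in the interior of $\mathcal N_{k-1}$.

The next proposition expresses the fact that the flow of $b_k$ moves $z$ across the whole of $D_0$. Let $w_{ik}=w_i-d_{ik}w_0$, where the constant $d_{ik}$ is chosen so that $\int w_{ik}\,d\mu_{p_{\alpha_k}}=0$.

**Proposition 5.3.** *For each $i\le k$ there are $\mathcal A_{ik}\in\Psi^1$ and $\mathcal E_{ik}\in\Psi^0$ such that*
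$$\sqrt{-1}\,[\mathcal A_{ik},Q_k]=\operatorname{Op}(w_{ik})+\mathcal E_{ik},\qquad\|\sigma(\mathcal E_{ik})\|_{L^2(\mu_{H_0})}<1/k . \tag{5.3}$$

*Proof.* Write $w=w_{ik}$. As $w$ has mean zero, $w=\tilde w'(y_k)$ for a function $\tilde w$ compactly supported in $D_0$. Choose a smooth odd function $\gamma$ on the circle such that $0\le\gamma(\psi)\sin\psi\le1$, with $\gamma(\psi)\sin\psi=1$ outside a set of very small measure. Put
$$a=p_{\alpha_k}\,\tilde w(y_k)\,\gamma(\psi_k).$$
Lemma 5.2 gives an operator $\hat a$, and $\mathcal A=W_k\hat aW_k^*$ commutes with $P_k$. Since $\beta=1$ on $D_0$, (5.1) gives
$$X_ab_k=-q_k\,w\,\gamma(\psi_k)\sin\psi_k . \tag{5.4}$$

We next remove the contributions of the earlier stages. For $1\le j<k$, let $\tau_j$ be the translation $\varphi_2\mapsto\varphi_2+\pi/q_j$ of $\{0<z<1\}$. It adds $\pi$ to $\psi_j$, and it preserves $\psi_l$ for every $l>j$. Hence it changes the sign of $b_j$, preserves $a$, and commutes with $G_{j+1},\dots,G_k$. For $G_{j+1}$, this uses the $\pi$-periodicity in Lemma 5.1.

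It follows that $\tau_j$ changes the sign of
$$X_a\big(b_j\circ\Theta_j^{-1}\circ\Theta_k\big)=X_a\big(b_j\circ G_{j+1}\circ\dots\circ G_k\big).$$
But $\tau_j$ maps each closed orbit of $p_{\alpha_k}$ to itself, commuting with the flow. So this function has average zero on every orbit. It is supported in $\mathcal R$, where the flow is periodic. Integrating along the orbits, we find a smooth function $c$ of degree zero with
$$X_{p_{\alpha_k}}c=\sum_{1\le j<k}\delta_jX_a\big(b_j\circ\Theta_j^{-1}\circ\Theta_k\big).$$

Let $\mathcal C\in\Psi^{-1}$ have principal symbol $(c/2p_{\alpha_k})\circ\Theta_k^{-1}$. Then the principal symbols of $[\mathcal C,P_k^2]$ and $[\mathcal A,B_{k-1}]$ cancel. By (5.4), the operator $\sqrt{-1}\,[\mathcal A+\mathcal C,Q_k]$ has order zero and principal symbol
$$-\delta_kq_k\big(w\,\gamma(\psi_k)\sin\psi_k\big)\circ\Theta_k^{-1}.$$

We have $w\circ\Theta_k^{-1}=w$, because $w$ is constant on $U_0$. Taking $\mathcal A_{ik}=-(\delta_kq_k)^{-1}(\mathcal A+\mathcal C)$, we obtain (5.3) with
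$$\sigma(\mathcal E_{ik})=-\big(w\,(1-\gamma(\psi_k)\sin\psi_k)\big)\circ\Theta_k^{-1}.$$
This is as small as we please in $L^2$, by the choice of $\gamma$. $\square$

**Step 4: the energy scale.** Put $T_\lambda=(1+\Lambda^2/\lambda^2)^{-1}$. The local Weyl law on the round sphere gives, for $A\in\Psi^0$,
$$\lim_{\lambda\to\infty}\lambda^{-1}\|AT_\lambda\|_{HS}=\|\sigma(A)\|_{L^2(\mu_{H_0})}. \tag{5.5}$$

The commutator is a continuous bilinear map $\Psi^1\times\Psi^{-1}\to\mathcal L(H^{-1},L^2)$. So there is a continuous seminorm $|\cdot|_*$ on $\Psi^{-1}$ such that, for each $\mathcal A\in\Psi^1$,
$$\|[\mathcal A,R]\|_{H^{-1}\to L^2}\le C(\mathcal A)\,|R|_*\qquad\text{for all }R\in\Psi^{-1}.$$

We choose $\lambda_k\ge k$ so large that
$$\|\mathcal E_{ik}T_{\lambda_k}\|_{HS}\le\lambda_k/k,\qquad C(\mathcal A_{ik})\le\lambda_k/k,\qquad i\le k. \tag{5.6}$$
Finally, we choose $\mathcal N_k\subset\mathcal N_{k-1}$ so small that, for every $(P,B)\in\mathcal N_k$, the estimate (5.2) holds for $p=\operatorname{Re}\sigma(P)$, and
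$$\big\|[\mathcal A_{ik},P^2+B-Q_k]\big\|_{H^3\to L^2}\le\lambda_k^{-4},\qquad i\le k. \tag{5.7}$$
This completes stage $k$.

### 5.4. The limit

The pairs $(P_k,B_k)$ converge to a pair $(P,B)$ that lies in every $\mathcal N_k$. Put
$$Q=P^2+B,\qquad p=\sigma(P),\qquad\alpha=\lim\alpha_k .$$
Then $Q\in\mathcal P^2$ is real and symmetric, and $p$ is a symmetric reversible Hamiltonian. The number $\alpha$ is irrational, since its binary expansion is infinite and has arbitrarily long gaps.

**Proposition 5.4.** *The flow of $p$ preserves $U_0^+$ and is ergodic on it. Outside $U_0$ we have $p=p_\alpha$.*

*Proof.* The second statement holds because $\Theta_k$ is the identity outside $U_0$. It implies that the complement of $U_0$ is invariant, and hence so is the component $U_0^+$.

By (5.2), the projection of $f_i$ onto the invariant functions on $U_0^+$ is within $2/k$ of a constant in $L^1$, for every $k\ge i$. It is therefore constant. The $f_i$ are dense, so the flow is ergodic. $\square$

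The next proposition allows an arbitrary perturbation of order $-1$. This is what lets us pass to a differential operator.

**Proposition 5.5.** *Let $R\in\Psi^{-1}$ be self-adjoint, and let $(v_j,E_j)$ be an orthonormal basis of eigenpairs of $Q+R$. If $a\in C_c^\infty(D_0)$ is real and symmetric, and $\int a\,d\mu_p=0$, then*
$$\mathcal V(a):=\limsup_{k\to\infty}\lambda_k^{-2}\sum_{E_j\le\lambda_k^2}\big|\langle\operatorname{Op}(a)v_j,v_j\rangle\big|=0 .$$

*Proof.* The constants in this proof may depend on $Q+R$, but not on $k$. The operator $Q+R$ is elliptic of order two and bounded below. It has $O(\lambda^2)$ eigenvalues below $\lambda^2$, and for $\lambda\ge1$,
$$\max_{E_j\le\lambda^2}\|v_j\|_{H^3}\le C\lambda^3,\qquad\sum_{E_j\le\lambda^2}\|v_j\|_{H^{-1}}\le C\lambda . \tag{5.8}$$

Let $\pi_\lambda$ be the projection onto the eigenfunctions with $E_j\le\lambda^2$. Ellipticity gives $\|T_\lambda^{-1}\pi_\lambda\|\le C$. By the Cauchy–Schwarz inequality,
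$$\sum_{E_j\le\lambda^2}|\langle Av_j,v_j\rangle|\le C\lambda\|A\pi_\lambda\|_{HS}\le C\lambda\|AT_\lambda\|_{HS} \tag{5.9}$$
for $A\in\Psi^0$. With (5.5), this shows that $\mathcal V$ is a seminorm on $C^\infty(Y)$ satisfying
$$\mathcal V(a)\le C\|a\|_{L^2}. \tag{5.10}$$

We now exhibit two families on which $\mathcal V$ vanishes. First, for $c\in C^\infty(Y)$, the commutator $\sqrt{-1}\,[Q+R,\operatorname{Op}(c/2p)]$ has principal symbol $X_pc$ and zero diagonal matrix elements. Hence $\mathcal V(X_pc)=0$.

Second, fix $i$ and let $k\ge i$. The commutator $[\mathcal A_{ik},Q+R]$ also has zero diagonal matrix elements. By (5.3),
$$\big|\langle\operatorname{Op}(w_{ik})v_j,v_j\rangle\big|\le|\langle\mathcal E_{ik}v_j,v_j\rangle|+\big\|[\mathcal A_{ik},Q-Q_k]v_j\big\|+\big\|[\mathcal A_{ik},R]v_j\big\| .$$
We sum over $E_j\le\lambda_k^2$ and apply (5.6)–(5.9). The three terms contribute at most
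$$C\lambda_k^2/k,\qquad C\lambda_k,\qquad C|R|_*\lambda_k^2/k$$
respectively. Since $d_{ik}$ converges to some $d_i$ as $k\to\infty$, we obtain $\mathcal V(w_i-d_iw_0)=0$.

Each $\Theta_k$ is symplectic and preserves $w_{ik}$. Thus $w_{ik}$ has mean zero for $\mu_{\sigma(P_k)}$, and $w_i-d_iw_0$ has mean zero for $\mu_p$.

Now let $a$ be as in the statement. By the mean ergodic theorem, its time averages converge in $L^2$ to an invariant function $a^*$. Each time average differs from $a$ by a function $X_pc$ with $c$ smooth.

The function $a^*$ is symmetric, has mean zero and vanishes outside $D_0$. It is constant on $U_0$ by Proposition 5.4. On $D_0\setminus U_0$ it depends only on $|z|$, because $\alpha$ is irrational. So $a^*$ lies in the $L^2$ closure of the functions $w_i-d_iw_0$. By (5.10), $\mathcal V(a)=0$. $\square$

## 6. Main results

It remains to turn $Q$ into a Schrödinger operator. We use the homological equation twice: in its nonlinear form for the metric, and in its linear form for the potential.

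**Proposition 6.1.** *There exist a symmetric metric $g$ on $S^2$, a symmetric smooth real potential $V$, a homogeneous symplectomorphism $\Psi$ commuting with $r$, and a unitary operator $\mathcal W$ such that $p=\|\xi\|_g\circ\Psi$ and*
$$\mathcal W^*(\Delta_g+V)\mathcal W=Q+R,\qquad R\in\Psi^{-1}.$$
*Moreover, $\mathcal W^*\operatorname{Op}(a)\mathcal W-\operatorname{Op}(a\circ\Psi)\in\Psi^{-1}$ for every $a\in C^\infty(Y)$. The metric can be taken $\varepsilon$-close to $g_0$ in $C^m$.*

*Proof.* By the choice of $q_0$ and $\mathcal N_0$, Proposition 4.2 applies to $p$ with $g_*=g_0$. It gives a symmetric metric $g$ of positive curvature, and a map $\Psi$ generated by symmetric odd Hamiltonians $F_t$.

Let $\mathcal W_1$ be the time-one propagator of $\operatorname{Op}(F_t)$. It is real and symmetric. By Egorov's theorem, $\mathcal W_1Q\mathcal W_1^*$ lies in $\mathcal P^2$ and has principal symbol $\|\xi\|_g^2$. It therefore has the same principal and subprincipal symbols as $\Delta_g$, so
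$$\mathcal W_1Q\mathcal W_1^*-\Delta_g\in\Psi^0 .$$
This difference is self-adjoint, real and symmetric. Its principal symbol $f$ is thus real, even and symmetric.

Proposition 3.1 gives $f=X\chi+V$, where $X$ is the geodesic vector field of $g$ and $V$ is a symmetric function on $S^2$. Let $A=\operatorname{Op}(\chi/2\|\xi\|_g)$, which has order $-1$. Then $i[A,\Delta_g]$ has principal symbol $-X\chi$. Hence
$$e^{iA}\mathcal W_1Q\mathcal W_1^*e^{-iA}-(\Delta_g+V)\in\Psi^{-1}.$$
We take $\mathcal W=e^{iA}\mathcal W_1$. The assertion about $\operatorname{Op}(a)$ follows from Egorov's theorem, since $e^{iA}-1\in\Psi^{-1}$. $\square$

*Proof of Theorem 1.2.* We restrict $g$ and $V$ to $M=\{x_3\ge0\}$. The metric is symmetric, so the billiard flow on $M$ is the quotient by $r$ of the geodesic flow on $S^2$. Let $U$ and $D$ be the images of $\Psi(U_0)$ and $\Psi(D_0)$ in this quotient.

The reflection exchanges the two components of $U_0$. Hence the billiard flow on $U$ is isomorphic to the flow of $p$ on $U_0^+$, which is ergodic by Proposition 5.4. On the complement of $U$, the smooth symmetric function $z^2\circ\Psi^{-1}$ is a first integral. It is independent of the Hamiltonian outside a null set, and its regular level sets are invariant Lagrangian tori. This proves (1).

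For the round metric, $z$ is uniformly distributed on $[-1,1]$. So (2) holds when $\varepsilon_0$ is small and $p$ is close to $H_0$.

Dirichlet eigenfunctions on $M$ extend by odd reflection to eigenfunctions of $\Delta_g+V$ on $S^2$. We normalise the extensions and complete them to an orthonormal eigenbasis. Applying $\mathcal W^*$ gives an orthonormal eigenbasis of $Q+R$.

Let $N_k$ be the number of Dirichlet eigenvalues that are at most $\lambda_k^2$. By Weyl's law, $N_k$ is comparable to $\lambda_k^2$. Given $a$ as in (3), which we may take to be real, let $\tilde a$ be its symmetric extension to $Y$. Up to $o(1)$, the matrix elements of $\operatorname{Op}(a)$ are those of $\operatorname{Op}(\tilde a)$ on the normalised extensions. The symbol $\tilde a\circ\Psi$ is symmetric, is supported in $D_0$, and has mean zero for $\mu_p$. Propositions 6.1 and 5.5 now give (1.1).

Finally, choose $a$ as in (3) with $\int_Ua\,d\mu_L\ne0$. For example, take a bump function in $U$ minus a bump function of the same integral in $D\setminus\overline U$. If $(u_j)_{j\in A}$ equidistributes in $U$, then $\langle\operatorname{Op}(a)u_j,u_j\rangle$ has a nonzero limit along $A$. By (1.1),
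$$\#\big(A\cap[1,N_k]\big)=o(N_k).$$
Thus $A$ has lower density zero, whereas Conjecture 1.1 requires it to have density $\mu_L(U)>1/4$. $\square$
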